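# Global weak solutions for compressible fluids with arbitrary anisotropic viscosity, and for FENE polymers without centre-of-mass diffusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global finite-energy weak solutions of the three-dimensional compressible Navier–Stokes equations for every constant, strongly elliptic viscosity tensor and every adiabatic exponent $\gamma>3/2$. Neither the data nor the anisotropy is small. The same method gives large-data weak solutions for FENE bead-spring chains without centre-of-mass diffusion, in a compressible solvent with a hard-sphere pressure law. The proof estimates the fluctuations of an approximating sequence and, for the polymers, uses the stress–entropy cancellation of kinetic polymer theory.

## 1. Introduction

### 1.1 Results

Let $\Omega\subset\mathbb R^3$ be a bounded smooth domain, let $T>0$ be arbitrary, and put $Q=(0,T)\times\Omega$. Let $\mathbb A$ be a constant linear map on $3\times3$ matrices such that, for some $\alpha>0$,
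$$\mathbb A(a\otimes\xi):(a\otimes\xi)\ge\alpha|a|^2|\xi|^2\qquad(a,\xi\in\mathbb R^3).\tag{1.1}$$
No symmetry is assumed. We consider
$$\begin{gathered}\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad u|_{\partial\Omega}=0,\qquad(\rho,\rho u)|_{t=0}=(\rho_0,m_0),\\
\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p(\rho)=\operatorname{div}(\mathbb A\nabla u+\sigma),\end{gathered}\tag{1.2}$$
with one of two pressure laws.

* **(G)** $p(\rho)=\rho^\gamma$ with $\gamma>3/2$. Put $P=p/(\gamma-1)$.
* **(H)** $p\in C^2([0,1))$, $p(0)=0$, $\inf p'>0$, and $(1-\rho)^\kappa p(\rho)$ has a finite positive limit as $\rho\uparrow1$, for some $\kappa\ge3$. Put $e(\rho)=\int_{1/2}^\rho p(z)z^{-2}dz$ and $P=\rho e$, with $p=P=\infty$ for $\rho\ge1$. This includes the Carnahan–Starling law.

The fluid energy is $E=\int_\Omega\big(|\rho u|^2/(2\rho)+P(\rho)\big)$. We always assume $\rho_0\ge0$, $m_0=0$ on $\{\rho_0=0\}$, and $E(0)<\infty$.

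A *weak solution* has $\rho\ge0$, $u\in L^2(0,T;H^1_0)$, $E\in L^\infty(0,T)$ and $p(\rho)\in L^1(Q)$. It satisfies (1.2), including the initial data, in distributions. After extension by zero, it satisfies in $[0,T)\times\mathbb R^3$ both the continuity equation and
$$\partial_tb(\rho)+\operatorname{div}(b(\rho)u)=(b(\rho)-\rho b'(\rho))\operatorname{div}u,\tag{1.3}$$
with datum $b(\rho_0)$, for all $b\in C^1$ that are constant for large arguments.

**Theorem A.** *Assume (1.1), (G) and $\sigma=0$. For all finite-energy data, (1.2) has a weak solution with*
$$E(t)+\int_0^t\!\!\int_\Omega\mathbb A\nabla u:\nabla u\le E(0)\quad\text{for a.e. }t.$$

For the polymers, let $q=(q_1,\dots,q_\ell)\in B=\prod_i\{q_i\in\mathbb R^3:|q_i|^2<b_i\}$, with $b_i>2$. Let $M$ be the probability density proportional to $\prod_i(1-|q_i|^2/b_i)^{b_i/2}$. Let $\mathsf R$ be a constant symmetric positive definite matrix on $\mathbb R^{3\ell}$, and let $\mathfrak z\ge0$. Write $Aq=(Aq_1,\dots,Aq_\ell)$. The Fokker–Planck equation and the Kramers stress are
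$$\begin{gathered}\partial_t\psi+\operatorname{div}_x(u\psi)+\operatorname{div}_q((\nabla u)q\,\psi)=\operatorname{div}_q\big(M\mathsf R\nabla_q(\psi/M)\big),\\
\sigma=\sum_i\int_BM\nabla_{q_i}(\psi/M)\otimes q_i\,dq-(\Xi+\mathfrak z\Xi^2)\mathrm{Id},\qquad\Xi=\int_B\psi\,dq.\end{gathered}\tag{1.4}$$
The equation is tested with functions in $C^1_c([0,T)\times\overline\Omega\times\overline B)$. This encodes the no-flux condition and the datum $\psi_0$.

**Theorem B.** *Assume (1.1) and (H). Let $\psi_0\ge0$ satisfy $\int_B\psi_0\,dq\le c_*\rho_0$ for some constant $c_*$, and $\iint\psi_0\log^+(\psi_0/M)<\infty$. Then (1.2), (1.4) has a weak solution with $\psi\ge0$, $\Xi\le c_*\rho$ and $\sigma\in L^2(Q)$. The free energy $\mathcal E=E+\mathfrak z\int\Xi^2+\iint\psi\log(\psi/M)$ satisfies, for a.e. $t$,*
$$\mathcal E(t)+\int_0^t\!\!\int_\Omega\Big(\mathbb A\nabla u:\nabla u+4\int_BM\big|\mathsf R^{1/2}\nabla_q\sqrt{\psi/M}\big|^2dq\Big)\le\mathcal E(0).$$

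### 1.2 Previous results and what is new

For isotropic viscosity, Theorem A is due to Lions [19] for $\gamma\ge9/5$ and to Feireisl, Novotný and Petzeltová [16] for $\gamma>3/2$. Recent preprints reach $\gamma>4/3$ [18] and $\gamma>9/8$ [20], still for isotropic viscosity.

With anisotropy the effective viscous flux is nonlocal, and the sign used in those proofs is lost. To my knowledge, the best large-data result for the evolution problem is that of Bresch and Jabin [9]. It requires small anisotropy and a large exponent, $\gamma>2+\sqrt{10}/2$. Bresch and Burtea treated arbitrary anisotropy without inertia [6], the stationary problem with $\gamma>3$ under a smallness condition [7], and solutions of small energy [8]. Solutions in a weaker, dissipative sense are studied in [24].

**Theorem A removes the smallness of the anisotropy and reaches $\gamma>3/2$.**

For compressible FENE fluids, large-data weak solutions were known with centre-of-mass diffusion $\varepsilon\Delta_x\psi$, by Barrett and Süli [3]. Without that term, the compressible results I know are local in time or near equilibrium [5, 12]. Masmoudi [21] solved the incompressible dumbbell problem without diffusion, under an additional $\log^2$ moment assumption.

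**Theorem B is new even for isotropic viscosity and one spring, and it needs only finite entropy.**

We do not treat $\gamma\le3/2$, polymers with the law (G), or the non-monotone pressures and time-dependent coefficients allowed in [9].

### 1.3 The idea

For the polymers in Theorem B we rely on the mechanism used by Breit and Mensah [4] for a polymer fluid interacting with a shell, which builds on work of Barrett–Süli and on [10]. It has three parts.

1. The work of the extra stress is cancelled by the entropy balance of the transported variable.
2. The dissipation, together with a bound on the number density, puts the stress in $L^2$.
3. Applying the same mollifier to the stress and to the velocity gradient preserves the cancellation.

In [4], compactness then comes from spatial diffusion. We have no such diffusion. Instead, in both theorems, we estimate *fluctuations*, in a way that resembles the first two steps if the pressure is viewed as one more extra stress. The pressure is not known to lie in $L^2$, but the dissipation does put its fluctuation in $L^2$. The work of the total stress fluctuation is then well defined, and it has a sign for every elliptic $\mathbb A$ (Proposition 4.3).

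For Theorem A alone, set $\sigma=0$ and skip Sections 2 and 6. We write $L^aL^b$ for $L^a(0,T;L^b)$.

## 2. Polymers along trajectories

For $f,g\ge0$ on $B$ with $\int Mf,\int Mg\le c_*$, put
$$H(f)=\int M(f\log f-f+1),\qquad I(f)=4\int M|\mathsf R^{1/2}\nabla\sqrt f|^2,$$
$$\tau(f)=\sum_i\int M\nabla_{q_i}f\otimes q_i,\qquad d(f,g)^2=\int M\frac{(f-g)^2}{f+g}\le\|f-g\|_{L^1_M}.$$

Let $U=-\log M$. Since $b_i>2$, Hardy's inequality $\|v\nabla U\|_{L^2_M}\le C\|v\|_{H^1_M}$ holds (see [21], applied in each factor). It implies that $C_c^\infty(B)$ is dense in $H^1_M$ and that $H^1_M\subset L^2_M$ is compact. Integration by parts gives $\tau(f)=\int Mf(\sum_i\nabla_{q_i}U\otimes q_i-\ell\,\mathrm{Id})$. By Cauchy–Schwarz and Hardy,
$$|\tau(f)|^2\le CI(f),\qquad|\tau(f)-\tau(g)|^2\le Cd(f,g)^2(1+I(f)+I(g)).\tag{2.1}$$

For a matrix path $A\in L^2(0,T)$, consider
$$\frac d{dt}\int Mf\zeta=\int M(fAq-\mathsf R\nabla f)\cdot\nabla\zeta\quad(\zeta\in C^1(\overline B)),\qquad f(0)=f_0.\tag{2.2}$$

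**Lemma 2.1.** *Let $H(f_0)<\infty$. There are nonnegative solutions $f_A\in C([0,T];L^1_M)$ of (2.2), depending causally on $A$ and measurably on $f_0$, with these properties.*

*(a) $H(f_A(t))+\int_0^tI(f_A)\le H(f_0)+\int_0^t\tau(f_A):A$. Hence $\int_0^tI(f_A)\le C(H(f_0)+\|A\|_{L^2(0,t)}^2)$.*

*(b) If $A_j\rightharpoonup A$ in $L^2$, then $f_{A_j}\to f_A$ in $C([0,T];L^1_M)$ and $\tau(f_{A_j})\to\tau(f_A)$ in $L^2(0,T)$.*

*(c) Given $\bar A$, $t_0\in[0,T)$ and $\eta>0$, there is $t_1>t_0$ such that*
$$d(f_A(t),f_{\bar A}(t))\le\eta\|A-\bar A\|_{L^2(0,t)}$$
*for all $t\le t_1$ and all $A$ equal to $\bar A$ on $(0,t_0)$.*

*Proof.* First let $f_0\in L^2_M$. Galerkin's method gives a unique solution in $C([0,T];L^2_M)\cap L^2H^1_M$ with $\partial_tf\in L^2(H^1_M)'$. The bounds depend only on $\|f_0\|_{L^2_M}$ and $\|A\|_{L^2}$. Testing with $f_-$ and with $1$ gives positivity and conservation of mass, hence $L^1_M$ contraction. Testing with $\log(f+\varepsilon)$ and letting $\varepsilon\to0$ gives (a), with equality.

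For (b), the Aubin–Lions lemma and uniqueness give $w_j=f_{A_j}-f_A\to0$ in $L^2L^2_M$. An integration by parts and Hardy's inequality give
$$\tfrac d{dt}\|w_j\|_{L^2_M}^2\le C|A_j|^2\|w_j\|_{L^2_M}^2+C|A_j-A|\,\|f_A\|_{H^1_M}\|w_j\|_{L^2_M}.$$
The last term tends to zero in $L^1(0,T)$, by Cauchy–Schwarz and dominated convergence. So $w_j\to0$ uniformly in time, and (2.1) gives convergence of the stress.

For (c), put $a=f_A+\varepsilon$, $b=f_{\bar A}+\varepsilon$ and $\Phi(a,b)=(a-b)^2/(a+b)$. This function is convex, with bounded first and second derivatives on $[\varepsilon,\infty)^2$. It satisfies $b\Phi_b^2\le9\Phi$, and homogeneity gives $a\nabla\Phi_a+b\nabla\Phi_b=0$. Test the two equations with $\Phi_a$ and $\Phi_b$. The diffusion has a favourable sign, so
$$\frac d{dt}\int M\Phi\le\int\Phi_b\operatorname{div}_q\big(Mb\,(A-\bar A)q\big)+C\varepsilon(|A|+|\bar A|).$$
By Hardy's inequality for $\sqrt b$, the integral on the right is at most $C|A-\bar A|(\int M\Phi)^{1/2}(1+I(f_{\bar A}))^{1/2}$. Letting $\varepsilon\to0$, we obtain for $t\le t_1$
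$$d(f_A(t),f_{\bar A}(t))\le C\|A-\bar A\|_{L^2(0,t)}\Big(\int_{t_0}^{t_1}(1+I(f_{\bar A}))\Big)^{1/2}.\tag{2.3}$$

For general $f_0$, let $f_A^j$ have datum $\min(f_0,j)$. By contraction and positivity, $f_A^j$ increases to a limit $f_A$ in $C([0,T];L^1_M)$, uniformly in $A$. Lower semicontinuity and (2.1) give (2.2), (a) and (b).

Dominated convergence gives $H(f^j_{\bar A}(t))\to H(f_{\bar A}(t))$. The entropy equality therefore yields
$$\lim_j\int_{t_0}^{t_1}I(f^j_{\bar A})=H(f_{\bar A}(t_0))-H(f_{\bar A}(t_1))+\int_{t_0}^{t_1}\tau(f_{\bar A}):\bar A.$$
Since $H$ is lower semicontinuous, this tends to zero as $t_1\downarrow t_0$. Now (2.3) for $f^j$ gives (c). ∎

Let $\mathfrak m=\rho_0\,dy$, $f_0(y)=\psi_0(y)/(\rho_0(y)M)$ and $c(y)=\int Mf_0(y)\le c_*$. Then $\int H(f_0)\,d\mathfrak m<\infty$.

A *history* is a pair $\omega=(A,D)\in\mathcal H=L^2(0,T;\mathbb R^{3\times3}\times\mathbb R)$. For each label $y$ it determines $f_A$, a density and a stress per unit mass:
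$$r(t)=\min\Big(1,\rho_0(y)\exp\Big(-\int_0^tD\Big)\Big),\qquad S=\tau(f_A)-(c+\mathfrak zc^2r)\mathrm{Id}.$$
The map $\omega\mapsto S$ takes weakly convergent sequences to strongly convergent sequences in $L^2(0,T)$, and
$$\|S\|_{L^2(0,t)}^2\le C\big(1+H(f_0(y))+\|\omega\|_{L^2(0,t)}^2\big).\tag{2.4}$$

The next lemma says that the stress is almost monotone in the history for short times, however large the perturbation.

**Lemma 2.2.** *Fix $y$, a history $\bar\omega=(\bar A,\bar D)$ with density $\bar r$ and stress $\bar S$, and $t_0\in[0,T)$. There is $C$ such that every $\varepsilon>0$ admits $t_1>t_0$ with the following property. If $\omega=\bar\omega$ on $(0,t_0)$, $t\le t_1$ and $a=\|\omega-\bar\omega\|_{L^2(0,t)}$, then*
$$\int_0^t|S-\bar S|^2\le Ca^2,\qquad\int_0^t(S-\bar S):(A-\bar A)\ge-\varepsilon a^2.$$

*Proof.* Take $\eta\le1$ and $t_1\le t_0+\eta^2$ as in Lemma 2.1(c). On $(0,t)$, both $d(f_A,f_{\bar A})$ and $|r-\bar r|$ are at most $C\min(1,\eta a)$. By (2.1) and Lemma 2.1(a),
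$$\int_0^t|S-\bar S|^2\le C\min(1,\eta^2a^2)(1+a^2)\le Ca^2.$$
For $a\le R$, this bounds the second integral below by $-C\eta(1+R)a^2$.

For large $a$ we use the entropy cancellation:
$$\int_0^t\tau(f_A):(A-\bar A)\ge-H(f_0)+\int_0^t\big(I(f_A)-C|\bar A|I(f_A)^{1/2}\big)\ge-C.$$
The remainder $S-\bar S-\tau(f_A)$ is bounded in $L^2$ independently of $\omega$. So the second integral is at least $-C(1+a)$. Choose $R$ so that this is at least $-\varepsilon a^2$ for $a\ge R$, and then choose $\eta$. ∎

**Lemma 2.3.** *Let $0\le\rho\le1$ and $u\in L^2H^1_0$ solve the continuity equation with datum $\rho_0$. There is a flow $X(t,y)$ of $u$ with $X(t)_\#\mathfrak m=\rho(t)\,dx$. It is unique up to $\mathfrak m$-null sets and injective outside such a set. For a.e. $(t,y)$,*
$$\rho(t,X(t,y))=\rho_0(y)\exp\Big(-\int_0^t\operatorname{div}u(s,X(s,y))\,ds\Big).\tag{2.5}$$
*If $(\rho^n,u^n)$ are such pairs and $\int_Q\rho^n|u^n-u|\to0$, then $\sup_t|X^n-X|\to0$ in $\mathfrak m$-measure.*

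*Proof.* We follow [11]. The superposition principle [1, Theorem 8.2.1] gives a measure on integral curves of $u$ with marginals $\rho(t)\,dx$. Let $g\in L^2$ be the spatial maximal function of $|\nabla u|$. Outside a null set,
$$|u(t,x)-u(t,x')|\le C|x-x'|\,(g(t,x)+g(t,x')).$$
Since $\rho\le1$, almost every curve avoids this null set for a.e. $t$, and $g$ is integrable along it. By Gronwall's lemma, two such curves that meet coincide. This gives the flow, its uniqueness and its injectivity. Likewise
$$\sup_t|X^n-X|\le\exp\Big(C\int_0^T(g(X^n)+g(X))\Big)\int_0^T|u^n-u|(X^n),$$
which proves convergence in measure.

For bounded $w(y)$, the density $\rho_w$ of $X(t)_\#(w\mathfrak m)$ is a bounded solution of the continuity equation. By [13],
$$\partial_t(\rho\rho_w)+\operatorname{div}(\rho\rho_wu)=-\rho\rho_w\operatorname{div}u.$$
Integrate in $x$ and vary $w$. This gives $\frac d{dt}\rho(t,X)=-(\rho\operatorname{div}u)(t,X)$, which is (2.5). ∎

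For a function $G(t,y)$, let $X_\sharp G$ denote the density of $X(t)_\#(G(t,\cdot)\mathfrak m)$. By injectivity, $(X_\sharp G)(t,X)=\rho(t,X)\,G$.

## 3. Approximate solutions

Put $\mathbb SG=G+(\operatorname{tr}G)\mathrm{Id}$. We use the classical isotropic theory in the following form.

**Isotropic existence theorem.** *Assume (G) or (H). Let $\mu>0$ and $g\in L^\infty(Q)$. For finite-energy data, (1.2) with right-hand side $\operatorname{div}(\mu\mathbb S\nabla u)+g$ has a weak solution with*
$$E(t)+\mu\int_0^t\!\!\int\mathbb S\nabla u:\nabla u\le E(0)+\int_0^t\!\!\int g\cdot u.$$

For (G), see [16] and [22, Theorem 7.7]. For (H), see [17, Section 3] and [15]. The hard-sphere references use density-weighted forces. A prescribed bounded $g$ changes no step there: it is a fixed term, paired with test functions that are bounded in the pressure estimates and convergent in the effective flux identity. By weak continuity and lower semicontinuity the inequality holds for every $t$, so solutions can be restarted and concatenated.

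### 3.1 The scheme

Embed $\overline\Omega$ in a large torus $\mathbb T$ and extend $\rho,u$ by zero. Let $\mu=2|\mathbb A|^2/\alpha$ and $\mathbb B=\mu\mathbb S-\mathbb A$. With $\|v\|_*^2=\int_{\mathbb T}\mathbb S\nabla v:\nabla v$, we have
$$\Big|\int_{\mathbb T}\mathbb B\nabla v:\nabla w\Big|\le(\mu-\alpha/4)\|v\|_*\|w\|_*.\tag{3.1}$$
To see this, fix $|\xi|=1$ and let $\mathfrak a$ be the matrix $a\mapsto\mathbb A(a\otimes\xi)\xi$. Put $\mathfrak s=\mathrm{Id}+\xi\otimes\xi$ and $\mathfrak a_0=\mathfrak s^{-1/2}\mathfrak a\mathfrak s^{-1/2}$. Then $\mathfrak a_0a\cdot a\ge\frac\alpha2|a|^2$ and $|\mathfrak a_0|\le|\mathbb A|$. Hence $|\mu-\mathfrak a_0|^2\le\mu^2-\mu\alpha+|\mathbb A|^2\le(\mu-\alpha/4)^2$, and Plancherel's theorem gives (3.1).

Let $J_n$ be a standard even spatial mollifier at scale $1/n$, with symbol in $[0,1]$. Define the delayed average $\mathcal D_hF(t)=h^{-1}\int_{t-2h}^{t-h}F$, where $F=0$ for negative times. We solve the isotropic problem with
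$$g=\operatorname{div}J_n\mathcal D_h(\sigma-\mathbb B\nabla u).$$
In case (G), $\sigma=0$. In case (H), let $X$ be the flow of $u$ and set
$$\omega(y)=(J_n\nabla u,\operatorname{div}u)(\cdot,X(\cdot,y)),\qquad\theta(y)=\sup\{t\le T:\|\omega(y)\|^2_{L^2(0,t)}\le n\},$$
$$\sigma=X_\sharp(S\,\mathbf 1_{t<\theta}).$$
On $[jh,(j+1)h]$, the force $g$ is bounded and is determined by the solution on $[0,jh]$. So the solution exists by induction on $j$. It satisfies
$$E(t)+\mathcal Q^t(u)+\int_0^t\!\!\int J_n\mathcal D_h\sigma:\nabla u\le E(0),\tag{3.2}$$
where, by (3.1),
$$\mathcal Q^t(u):=\int_0^t\!\!\int(\mu\mathbb S\nabla u-\mathbb BJ_n\mathcal D_h\nabla u):\nabla u\ge\frac\alpha4\int_0^t\!\!\int|\nabla u|^2.$$

**Choice of $h$.** Fix $n$. By (2.4) and the stopping, $\|\sigma\|_{L^2}\le C_n$. Hence $\|\nabla u\|_{L^2}\le C_n$, independently of $h$. With $\hat S=S\mathbf 1_{(0,\theta)}$,
$$\|J_n\sigma(t+l)-J_n\sigma(t)\|_\infty\le C_n\int\Big(|\hat S(t+l)-\hat S(t)|+|\hat S(t)|\min(1,|X(t+l)-X(t)|)\Big)d\mathfrak m.$$
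For each $y$, Lemma 2.1(b) places $\hat S$ in a compact subset of $L^2(\mathbb R)$ independent of $h$. Its squared norm is at most $C_n(1+H(f_0(y)))$. Also $\int\sup_t|X(t+l)-X(t)|^2d\mathfrak m\le C_n|l|$.

By dominated convergence, $R:=(\mathcal D_h-1)J_n\sigma\to0$ in $L^2$ as $h\to0$. Choose $h_n\le n^{-2}$ so that $\|R\|_{L^2}\le1/n$. From now on the resulting objects carry the index $n$.

### 3.2 Uniform bounds

Since $J_n$ is symmetric, $\int_0^t\!\int J_n\sigma^n:\nabla u^n=\int\!\int_0^{t\wedge\theta^n}S^n:A^n\,ds\,d\mathfrak m$. Lemma 2.1(a) turns (3.2) into
$$\begin{aligned}&E^n(t)+\mathcal Q_n^t(u^n)+\int\Big(H(f^n(t\wedge\theta^n))+\int_0^{t\wedge\theta^n}I(f^n)\Big)d\mathfrak m\\
&\quad\le E(0)+\int\Big(H(f_0)+\int_0^{t\wedge\theta^n}(c+\mathfrak zc^2r^n)\operatorname{tr}A^n\Big)d\mathfrak m+\tfrac1n\|\nabla u^n\|_{L^2}.\end{aligned}\tag{3.3}$$
The polymer terms are absent in case (G). The right-hand side is at most $C(1+\|\nabla u^n\|_{L^2})$. So $E^n$ is bounded, $\nabla u^n$ and $\sigma^n$ are bounded in $L^2$, and $\omega^n$ is bounded in $L^2(\mathfrak m;\mathcal H)$. In particular $\mathfrak m(\theta^n<T)\le C/n$.

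Next,
$$p(\rho^n)\text{ is bounded in }L^{s_0}(Q)\text{ for some }s_0>1.\tag{3.4}$$
This is the usual Bogovskii estimate, which uses only an $L^2$ bound on the remaining stress $F$. Let $\mathcal B$ be the Bogovskii operator, applied after subtracting the spatial mean $b_\Omega$. Testing with $\mathcal Bb$, where $b=b(\rho^n)$ is first truncated, gives
$$\begin{aligned}\Big|\int_Qp\,(b-b_\Omega)\Big|\le{}&2\sup_t\int|\rho u||\mathcal Bb|+\int_Q(|F|+\rho|u|^2)|\nabla\mathcal Bb|\\&+\int_Q|\rho u|\big(|\mathcal B\operatorname{div}(bu)|+|\mathcal B((\rho b'-b)\operatorname{div}u)|\big).\end{aligned}$$

In case (G), take $b=(1+\rho)^\vartheta$ with $\vartheta>0$ small. Use the bounds on $\rho u$ in $L^\infty L^{2\gamma/(\gamma+1)}$ and on $\rho|u|^2$ in $L^1L^{3\gamma/(\gamma+3)}$. These spatial exponents exceed $6/5$ and $1$ respectively.

In case (H), the choice $b=\rho$ bounds $p$ in $L^1$, because the mean density is below $1$. Hence $(1-\rho)^{-1}$ is bounded in $L^\infty L^2\cap L^3L^3\subset L^{9/2}L^{18/7}$. Now take $b=(1-\rho)^{-1/8}$. It is bounded in $L^\infty L^{16}$, and $b'\operatorname{div}u$ is bounded in $L^{4/3}L^{16/15}$. The last term then pairs $L^4L^3$ with $L^{4/3}L^{3/2}$, and the other terms are bounded directly. This proves (3.4).

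### 3.3 Weak limits

The equations give the standard convergences along a subsequence, for some $\lambda\in[2,6)$:
$$u^n\rightharpoonup u\text{ in }L^2H^1_0,\qquad\rho^n\to\rho,\quad\rho^nu^n\to\rho u\ \text{ in }C_w([0,T];L^{\lambda'})\text{ and in }L^2H^{-1}.\tag{3.5}$$
Thus $\rho^nu^n\otimes u^n\to\rho u\otimes u$ in distributions. In case (H), expanding the square also gives $\int_Q\rho^n|u^n-u|^2\to0$.

The operators $J_n\mathcal D_{h_n}$ and their adjoints converge strongly to the identity on $L^2$. So the viscous stress converges weakly to $\mathbb A\nabla u$. Expanding $\mathcal Q_n^t(u^n-u)\ge0$ gives
$$\liminf_n\mathcal Q_n^t(u^n)\ge\int_0^t\!\!\int\mathbb A\nabla u:\nabla u.\tag{3.6}$$
It remains to identify the limits of $p(\rho^n)$ and $\sigma^n$.

## 4. The work of the stress fluctuation

A bar over a product denotes its weak limit in $L^1(Q)$. Only countably many such limits are used, so all exist along one subsequence. We need three definitions.

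* A sequence $z^n$ is **null** if it is bounded in $L^\infty L^s(\mathbb T)$ for all $s<\infty$ and tends to zero in $L^\infty H^{-1}$. We put $[z]=\big(\overline{|z|^2}\big)^{1/2}$, a function of $(t,x)$.
* Spatial Fourier multipliers $L_n$ are **admissible** if their matrix symbols satisfy $|\partial^al_n(\xi)|\le C_a|\xi|^{-|a|}$ for all $a$, uniformly in $n$. They are uniformly bounded on $L^s$ for $1<s<\infty$, and they preserve null sequences. The sequence $J_n$ is admissible.
* A sequence $b^n$ is **transported** if it is bounded in $L^\infty$ and $\partial_tb^n+\operatorname{div}(b^nu^n)=g^n$ with $g^n$ bounded in $L^2$.

Let $b^n$ be transported, with weak limits $b$ and $g$. By Arzelà–Ascoli, the *fluctuation* $\tilde b^n=b^n-b$ is null. Therefore $\partial_tb+\operatorname{div}(bu)=g$. Let $\mathcal Z$ be the class of finite sums of sequences $L_n\tilde b^n$ with $L_n$ admissible and $b^n$ transported.

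**Lemma 4.1.** *Let $z^n$ be null, $L_n$ admissible, and $w^n$ scalar and bounded in $L^2H^1$. Then $w^nL_nz^n-L_n(w^nz^n)\to0$ in $L^2L^\lambda$.*

*Proof.* Fix $\lambda<\lambda_1<6$. The part of $w^n$ with frequencies above $R$ tends to zero in $L^2L^{\lambda_1}$ as $R\to\infty$, uniformly in $n$. By Hölder's inequality, so does its contribution in $L^2L^\lambda$.

The rest is a finite sum of terms $a_k^n(t)e^{ik\cdot x}$ with $a_k^n$ bounded in $L^2(0,T)$. We have $|l_n(\xi+k)-l_n(\xi)|\le C_k/(1+|\xi|)$. So the commutator with $e^{ik\cdot x}$ has $L^2$ norm at most $C_k\|z^n\|_{H^{-1}}$, which tends to zero uniformly in $t$. Interpolate with its $L^6$ bound. ∎

This gives a **localisation principle**, as in Tartar's theory of H-measures [23]. Suppose that a quadratic inequality $\sum_i\int_{\mathbb T}L_n^iz\cdot\hat L_n^iz\ge0$, with finitely many admissible multipliers, holds for all $z\in L^2$. Then $\sum_i\overline{L^iz\cdot\hat L^iz}\ge0$ a.e., for every null sequence. To prove it, apply the inequality to $\varphi z^n$ with $\varphi\in C_c^\infty(Q)$, commute $\varphi$ with the multipliers, and pass to the limit.

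Put $\mathbb A_n=\mu\mathbb S-\mathbb BJ_n=(1-J_n)\mu\mathbb S+J_n\mathbb A$. Its symbol satisfies (1.1). For a matrix field $z$, let $v$ be the mean-zero solution of
$$\int_{\mathbb T}\mathbb A_n\nabla w:\nabla v=\int_{\mathbb T}z:\nabla w\qquad\text{for all }w\in H^1(\mathbb T),$$
and put $\Gamma_nz=\nabla v$. By uniform ellipticity, $\Gamma_n$ is admissible. For matrix fields $z,z'$ and scalar $\pi$ with mean $\pi_{\mathbb T}$,
$$\begin{gathered}\int z:\Gamma_nz\ge\alpha\|\Gamma_nz\|_2^2,\qquad\Big|\int z':\Gamma_nz\Big|\le C\|\Gamma_nz'\|_2\|z\|_2,\\
\|\pi-\pi_{\mathbb T}\|_2^2\le C\|\Gamma_n(-\pi\mathrm{Id}+J_nz)\|_2^2+C\|z\|_2^2.\end{gathered}\tag{4.1}$$
The first two follow by choosing $\nabla w=\Gamma_nz$, and the third by choosing $w=\nabla\Delta^{-1}\pi$. All three localise. For the second, apply Young's inequality with a rational parameter first.

The next lemma is a tensor form of the effective flux identity of Lions and Feireisl. Put $\Sigma^n=-p(\rho^n)\mathrm{Id}+J_n\sigma^n$.

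**Lemma 4.2.** *Let $z\in\mathcal Z$. Let $K_n=|\nabla|^{-1}L_n$ with $L_n$ admissible and $K_nz^n$ vector valued. Then*
$$\overline{(\mathbb A_n\nabla u+\Sigma):\nabla Kz}=0.\tag{4.2}$$
*For matrix-valued $z\in\mathcal Z$,*
$$\overline{z:\nabla u}=-\overline{\Sigma:\Gamma z}.\tag{4.3}$$

*Proof.* For (4.2), linearity and composition of multipliers let us assume $z^n=\tilde b^n$. The function $v^n=K_n\tilde b^n$ is bounded in $L^\infty W^{1,s}$ for all finite $s$ and tends to zero in $L^\infty L^2$. Hence it tends to zero uniformly. Moreover $\partial_tv^n$ is bounded in $L^2L^6$. So $\varphi v^n$ is a legitimate test function for $\varphi\in C_c^\infty(Q)$.

All terms in which a derivative falls on $\varphi$ tend to zero, as does the term with $R^n$. Removing the delay from the viscous term costs at most
$$C\|(\mathcal D_{h_n}^*-1)J_n\nabla(\varphi v^n)\|_{L^2}\le Cnh_n\to0.$$

The inertial term pairs $\varphi\rho^nu^n$ with
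$$(\partial_t+u^n\cdot\nabla)v^n=\big(u_j^n\partial_jK_n\tilde b^n-\partial_jK_n(u^n_j\tilde b^n)\big)-\partial_jK_n\big(b(u^n_j-u_j)\big)+K_n(g^n-g).$$
By (3.5), $\varphi\rho^nu^n$ is bounded in $L^\infty L^{\lambda'}$ and converges strongly in $L^2H^{-1}$. The first term contributes $o(1)$ by Lemma 4.1. The third tends weakly to zero in $L^2H^1$.

The second also tends weakly to zero in $L^2H^1$ if $b$ is replaced by a smooth $b'$. The replacement changes it in $L^1L^\lambda$ by at most $C\|b-b'\|_{L^2L^s}$, where $1/s=1/\lambda-1/6$. This is arbitrarily small, which proves (4.2).

For (4.3), take $\nabla v^n=\Gamma_nz^n$. The commutator of $J_n$ with $\varphi$ has norm $O(1/n)$ on $L^2$, and $u^n\otimes\nabla\varphi$ is bounded in $L^2H^1$. Therefore, up to $o(1)$,
$$\iint\varphi\,\mathbb A_n\nabla u^n:\nabla v^n=\iint\mathbb A_n\nabla(\varphi u^n):\nabla v^n=\iint z^n:\nabla(\varphi u^n)=\iint\varphi\,z^n:\nabla u^n.\qquad∎$$

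Let $\nu_{t,x}$ be the Young measure of $\rho^n$. Write $\langle F\rangle=\int F\,d\nu$, and let
$$V=\operatorname{Var}_\nu(p)\in[0,\infty].$$
Let $\chi$ be smooth and concave, with $\chi(s)=s$ for $s\le1$ and $\chi$ constant for $s\ge3$. Put $p_k=k\chi(p/k)$. By (1.3), $p_k(\rho^n)$ is transported.

We need the following property of $\sigma^n$. It is trivial in case (G) and is proved in Section 6 in case (H).

**(S)** There are transported sequences $\sigma_k^n$ such that
$$\sup_k\limsup_n\|\sigma_k^n\|_{L^2}<\infty,\qquad\lim_k\limsup_n\|\sigma^n-\sigma_k^n\|_{L^1}=0,$$
and $[\tilde\sigma_k-\tilde\sigma_l]\to0$ in $L^2(Q)$ as $k,l\to\infty$.

**Proposition 4.3.** *We have $V\in L^1(Q)$. Assume (S), and put $z_k^n=-\tilde p_k^n\mathrm{Id}+J_n\tilde\sigma_k^n$. Then $W=\lim_k\overline{z_k:\nabla u}$ exists in $L^1(Q)$ and $N=\lim_k[\Gamma z_k]$ exists in $L^2(Q)$. Almost everywhere,*
$$W\le-\alpha N^2,\tag{4.4}$$
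$$|\overline{z:\nabla u}|\le CN[z]\quad(z\in\mathcal Z),\tag{4.5}$$
$$V\le CN^2+C\lim_k[\tilde\sigma_k]^2.\tag{4.6}$$

*Proof.* Both $p_k$ and $p-p_k$ are nondecreasing functions of $p$. By (4.2) with $K=\nabla\Delta^{-1}$,
$$[\tilde p_k]^2=\operatorname{Var}_\nu(p_k)\le\operatorname{Cov}_\nu(p,p_k)=\overline{p\,\tilde p_k}=\overline{(\mathbb A_n\nabla u+J\sigma):\nabla^2\Delta^{-1}\tilde p_k}.$$
Integration gives $\int_Q[\tilde p_k]^2\le C(\int_Q[\tilde p_k]^2)^{1/2}$, with $C$ independent of $k$. By Fatou's lemma, $V\in L^1$.

We have $\operatorname{Var}_\nu(p-p_k)\le V$, and this variance tends to zero a.e. Together with (S), dominated convergence gives
$$[z_k-z_l]\to0\quad\text{in }L^2(Q)\text{ as }k,l\to\infty.\tag{4.7}$$
Hence $W$ and $N$ exist.

By (3.4) and (S), there is $s>1$ such that
$$\lim_k\limsup_n\|\Sigma^n+p_k(\rho^n)\mathrm{Id}-J_n\sigma_k^n\|_{L^s}=0.$$
The sequence $\Gamma_nz^n$ tends weakly to zero in every $L^{s'}$ with $s'<\infty$. So (4.3) becomes
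$$\overline{z:\nabla u}=-\lim_k\overline{z_k:\Gamma z}\quad\text{in }L^1(Q).$$
The localised second inequality of (4.1) now gives (4.5). Taking $z=z_l$ and using (4.7) and the first inequality of (4.1),
$$\overline{z_l:\nabla u}=-\overline{z_l:\Gamma z_l}+o(1)\le-\alpha[\Gamma z_l]^2+o(1)\quad\text{in }L^1(Q)\text{ as }l\to\infty.$$
This gives (4.4). The third inequality of (4.1) gives $[\tilde p_k]^2\le C[\Gamma z_k]^2+C[\tilde\sigma_k]^2$, and hence (4.6). ∎

## 5. Proof of Theorem A

Extend $(\rho^n,u^n)$ by $(\rho_0,0)$ to negative times. The continuity equation and (1.3) then hold across $t=0$.

**The limit is renormalised.** Since $|a-b|^\gamma\le|a^\gamma-b^\gamma|$, Jensen's inequality gives
$$\int|a-\rho|^{2\gamma}d\nu(a)\le\iint|p(a)-p(b)|^2d\nu(a)\,d\nu(b)=2V.$$
Hence, with $\chi_k=k\chi(\cdot/k)$,
$$\sup_k\limsup_n\|\chi_k(\rho^n)-\chi_k(\rho)\|_{L^{2\gamma}}<\infty.$$
Feireisl's lemma [14, Chapter 6] says that a weak limit of renormalised solutions, with velocities bounded in $L^2H^1$, is renormalised if this quantity is finite for an exponent above $2$. So $(\rho,u)$ satisfies (1.3).

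**The pressure defect is in $L^2$.** Let $\bar p=\langle p\rangle$, and suppose $\bar p>0$. Then
$$\rho=\langle p^{1/\gamma}\rangle\ge\bar p^{\,1/\gamma-1}\langle\min(p,\bar p)\rangle\ge\bar p^{\,1/\gamma}\big(1-V^{1/2}/\bar p\big)_+.$$
Raise this to the power $\gamma$ and use Bernoulli's inequality. With Jensen's inequality, we get
$$0\le\langle p\rangle-p(\rho)\le\gamma V^{1/2},$$
which is also true when $\bar p=0$. Thus $\delta:=\langle P\rangle-P(\rho)$ belongs to $L^2$.

**The equation for the defect.** Put $P_k(a)=a\int_0^ap_k(s)s^{-2}ds$. This is a linear function plus a function allowed in (1.3), and $aP_k'-P_k=p_k$. Pass to the limit in the equation for $P_k(\rho^n)$ and subtract the equation for $P_k(\rho)$. For $\delta_k=\langle P_k\rangle-P_k(\rho)$ we obtain
$$\partial_t\delta_k+\operatorname{div}(\delta_ku)+(\langle p_k\rangle-p_k(\rho))\operatorname{div}u=-\overline{\tilde p_k\operatorname{div}u}=\overline{z_k:\nabla u}.$$
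Both $P_k$ and $P-P_k$ are convex, so $0\le\delta_k\le\delta$. Also
$$|\langle p_k\rangle-p_k(\rho)|\le\langle|p-p(\rho)|\rangle\le(1+\gamma)V^{1/2}.$$
Dominated convergence and (4.4) give
$$\partial_t\delta+\operatorname{div}(\delta u)+(\gamma-1)\delta\operatorname{div}u=W\le0.$$
Here $\delta$ and $W$ vanish for $t<0$ and outside $\Omega$.

**Conclusion.** We use the renormalisation $\delta^{1/\gamma}$ of Bresch and Burtea [6]. Since $\delta\in L^2$, $u\in L^2H^1$ and $W\in L^1$, the DiPerna–Lions lemma [13] applies with $F_\varepsilon(\delta)=(\delta+\varepsilon)^{1/\gamma}-\varepsilon^{1/\gamma}$. It gives
$$\partial_tF_\varepsilon(\delta)+\operatorname{div}(F_\varepsilon(\delta)u)+\big(\gamma\delta F_\varepsilon'(\delta)-F_\varepsilon(\delta)\big)\operatorname{div}u\le0.$$
The coefficient of $\operatorname{div}u$ equals $\varepsilon^{1/\gamma}-\varepsilon(\delta+\varepsilon)^{1/\gamma-1}$, which lies in $[0,\varepsilon^{1/\gamma}]$. Hence
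$$\int F_\varepsilon(\delta(t))\,dx\le\varepsilon^{1/\gamma}\|\operatorname{div}u\|_{L^1(Q)}\quad\text{for a.e. }t.$$
Letting $\varepsilon\to0$ gives $\delta=0$, so $p(\rho^n)\rightharpoonup p(\rho)$. The momentum equation passes to the limit. The energy inequality follows from (3.3), (3.6) and lower semicontinuity. ∎

## 6. Proof of Theorem B

### Step 1. Young measures of histories

By Lemma 2.3, $X^n\to X$ uniformly in time, in $\mathfrak m$-measure, where $X$ is the flow of $u$. Let
$$\bar\omega(y)=(\bar A,\bar D)=(\nabla u,\operatorname{div}u)(\cdot,X(\cdot,y)),$$
and let $\bar f,\bar r,\bar S$ be the quantities determined by this history. By (2.5), $\bar r=\rho(t,X)$ and $r^n=\rho^n(t,X^n)$.

The sequence $\omega^n$ is bounded in $L^2(\mathfrak m;\mathcal H)$, and balls of $\mathcal H$ are weakly compact and metrisable. The fundamental theorem on Young measures [2] gives a subsequence and probability measures $\mathsf P_y$ on $\mathcal H$. Writing $\mathsf E$ for their expectation, $\int\mathsf E\|\omega\|^2d\mathfrak m<\infty$ and
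$$\int G(y,\omega^n(y))\,d\mathfrak m\to\int\mathsf EG\,d\mathfrak m.$$
This holds whenever $G$ is measurable, weakly sequentially continuous in $\omega$, and uniformly integrable along the sequence. **We shall prove that $\mathsf P_y$ is the Dirac mass at $\bar\omega(y)$.**

Combining this with the convergence of the flows gives
$$X^n_\sharp G(\omega^n)\rightharpoonup X_\sharp\mathsf EG\quad\text{in }L^2(Q).\tag{6.1}$$
Here $G(t,y,\omega)$ is weak-to-weak sequentially continuous from $\mathcal H$ to $L^2(0,T)$, and $G(\omega^n)$ is bounded in $L^2(dt\,d\mathfrak m)$.

From now on, Eulerian functions are evaluated at $(t,X(t,y))$. Applying (6.1) to continuous functions of $r$ shows that the measure $a\,\nu(da)$ is $\bar r$ times the law of $r(t)$. Thus
$$\langle F\rangle=\bar r\,\mathsf E[F(r)/r]\qquad\text{if }F(0)=0.\tag{6.2}$$

Call $\beta$ *simple* if it is a finite sum of products $a(t)w(y)g(\omega)$. Here $a$ is smooth, $w$ is bounded, and $g$ is a bounded continuous function of finitely many bounded linear functionals. For simple $\beta$, the sequence $b^n=X^n_\sharp\beta(\omega^n)$ is transported, with source $X^n_\sharp\partial_t\beta$. Moreover $|b^n|^2=X^n_\sharp(r^n|\beta|^2)$. So (6.1) gives
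$$[\tilde b]^2=\Theta(\beta):=\bar r\,\mathsf E[r|\beta|^2]-\bar r^2|\mathsf E\beta|^2.\tag{6.3}$$
For matrix and scalar $\beta$ respectively, it also gives
$$\overline{J\tilde b:\nabla u}=\bar r\,\mathsf E[\beta:(A-\bar A)],\qquad\overline{\tilde b\operatorname{div}u}=\bar r\,\mathsf E[\beta(D-\bar D)].\tag{6.4}$$
The last identity holds also for $\beta=p_k(r)/r$, for which $b^n=p_k(\rho^n)$.

By (2.4), $S\in L^2(dt\,d\mathsf P_y\,d\mathfrak m)$. Choose simple $\beta_k\to S$ in this space, and put $\sigma_k^n=X^n_\sharp\beta_k(\omega^n)$. Since $\mathfrak m(\theta^n<T)\to0$,
$$\limsup_n\|\sigma^n-\sigma_k^n\|_{L^1}\le\iint\mathsf E|S-\beta_k|\,dt\,d\mathfrak m.$$
Also $\limsup_n\|X^n_\sharp\beta\|_{L^2}^2\le\iint\mathsf E|\beta|^2$ for simple $\beta$. Applied to $\beta_k$ and $\beta_k-\beta_l$, this completes the proof of (S).

### Step 2. Inequalities along one trajectory

For $\mathfrak m$-a.e. $y$, the functions $N^2$, $V$, $|\bar\omega|^2$, $\mathsf E|\omega|^2$ and $(1-\bar r)^{-2}$ are integrable in time. Fix such a $y$. Constants may now depend on it. Since $\bar r'=-\bar r\bar D$, both $\log\bar r$ and $\log(1-\bar r)$ are bounded.

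Let $Y=\int(a-\bar r)^2d\nu(a)$ be the variance of the density. Insert (6.3) and (6.4) into (4.5), for a countable family of functions $g(\omega)$ that is dense in every $L^2(\mathsf P_y)$. For a.e. $t$ and all $\beta\in L^2(\mathsf P_y)$, we get
$$\bar r\,\big|\mathsf E[\beta\cdot(\omega(t)-\bar\omega(t))]\big|\le CN\,\Theta(\beta)^{1/2}.$$
Take first $\beta=(\omega(t)-\bar\omega(t))/(r+\varepsilon)$ and let $\varepsilon\to0$. Then take $\beta$ constant, in which case $\Theta(\beta)=|\beta|^2Y$. This gives
$$\mathsf E|\omega-\bar\omega|^2\le\mathsf E\big[|\omega-\bar\omega|^2/r\big]\le CN^2,\qquad|\mathsf E(A-\bar A)|\le CNY^{1/2}.\tag{6.5}$$

Complete $(\bar r/r)\mathsf P_y$ to a probability measure by adding an atom of mass $\nu(\{0\})$ on which $r=0$. By (6.2), $\Theta(\beta)$ is the variance of $r\beta$ under this measure. Comparing $rS$ with the constant $\bar r\bar S$ gives $\Theta(S)\le2\mathsf E|S-\bar S|^2+2|\bar S|^2Y$. So (4.6) yields
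$$V\le C\big(N^2+\mathsf E|S-\bar S|^2+|\bar S|^2Y\big).\tag{6.6}$$

### Step 3. The defect of internal energy

Let $O=((1+\bar r)/2,1]$. The inequalities of Markov and Chebyshev give $\nu(O^c)\ge1/C$ and $\nu(O)\le CY$. Since $p$ is bounded on $O^c$, it follows that $\langle p\rangle\le C(1+V^{1/2})$. Therefore
$$\langle p^2\rangle\le C(1+V),\qquad\langle p^2\mathbf 1_O\rangle\le2V+2\langle p\rangle^2\nu(O)\le C(V+Y).$$
Taylor's formula gives
$$|p(a)-p(\bar r)-p'(\bar r)(a-\bar r)|\le C(a-\bar r)^2+p(a)\mathbf 1_O(a).$$
Integrating against $\nu$, we obtain
$$|\langle p\rangle-p(\bar r)|\le C(Y+Y^{1/2}V^{1/2}).\tag{6.7}$$

Put $Z=\mathsf Ee(r)-e(\bar r)=(\langle P\rangle-P(\bar r))/\bar r$. Since $P''\ge\inf p'>0$, we have $Y\le CZ$.

By (6.2) and (6.5), the function
$$\mathsf E[p(r)|D|/r]\le(\mathsf E[p(r)^2/r])^{1/2}(\mathsf E[D^2/r])^{1/2}$$
is integrable in time. Until $r$ reaches $1$, we have $\frac d{dt}e(r)=-p(r)D/r$. Since $e(1^-)=\infty$, almost surely $r$ never reaches $1$. Hence $Z$ is absolutely continuous, $Z(0)=0$, and
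$$\bar rZ'=-\bar r\,\mathsf E\Big[\frac{p(r)}r(D-\bar D)\Big]-\bar D\,(\langle p\rangle-p(\bar r)).$$
On the other hand, (6.4) and dominated convergence give
$$W=\bar r\,\mathsf E[S:(A-\bar A)]-\bar r\,\mathsf E\Big[\frac{p(r)}r(D-\bar D)\Big].$$
The pressure work cancels between these two identities. By (4.4), (6.5), (6.7) and $\bar r\le1$,
$$Z'+\alpha N^2\le-\mathsf E[(S-\bar S):(A-\bar A)]+C|\bar S|NZ^{1/2}+C|\bar D|(Z+Z^{1/2}V^{1/2}).$$
Young's inequality and (6.6) give, for every $\varepsilon>0$,
$$Z'+\alpha N^2\le-\mathsf E[(S-\bar S):(A-\bar A)]+\varepsilon N^2+\varepsilon\,\mathsf E|S-\bar S|^2+C_\varepsilon(1+|\bar S|^2+\bar D^2)Z.\tag{6.8}$$

### Step 4. The history is deterministic

Let $t_0\ge0$ be the largest time such that $\omega=\bar\omega$ on $(0,t_0)$, $\mathsf P_y$-almost surely. Then $Z(t_0)=0$. Suppose $t_0<T$.

Integrate (6.8) from $t_0$, apply Lemma 2.2 to each history, and use (6.5). For $t\in[t_0,t_1]$,
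$$Z(t)+(\alpha-C\varepsilon)\int_{t_0}^tN^2\le C_\varepsilon\int_{t_0}^t(1+|\bar S|^2+\bar D^2)Z,$$
where $C$ is independent of $\varepsilon$. Choose $\varepsilon$ with $C\varepsilon<\alpha$. Gronwall's lemma gives $Z=0$, and then $N=0$, on $(t_0,t_1)$. By (6.5), $\omega=\bar\omega$ there almost surely. This contradicts the choice of $t_0$.

Thus $\mathsf P_y=\delta_{\bar\omega(y)}$, and $Y=0$ along the trajectory.

### Step 5. Passage to the limit

The measure $\nu$ is a Dirac mass a.e. on $\{\rho>0\}$. It is also a Dirac mass on $\{\rho=0\}$, because densities are nonnegative. With (3.4), this gives $p(\rho^n)\to p(\rho)$ in $L^1(Q)$.

Define $\psi=M\,X_\sharp\bar f$. Then $\psi\ge0$ and $\Xi=X_\sharp c\le c_*\rho$. Test (2.2) with $\zeta(t,X(t,y),q)$ and integrate against $\mathfrak m$. This is the weak form of the Fokker–Planck equation in (1.4).

By (6.1) and $\mathfrak m(\theta^n<T)\to0$, we have $\sigma^n\rightharpoonup X_\sharp\bar S$ in $L^2$. Since $\tau$ is linear and $\Xi(t,X)=c\bar r$, this limit is the stress in (1.4). So the momentum equation holds. The density is bounded, hence renormalised by [13].

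It remains to pass to the limit in (3.3). By Lemma 2.1(b) and Step 4, $f^n\to\bar f$ in $C([0,T];L^1_M)$, in $\mathfrak m$-measure. Fatou's lemma, lower semicontinuity and (3.6) handle the left-hand side. The trace term on the right converges to
$$\int\!\!\int_0^t(c+\mathfrak zc^2\bar r)\bar D\,ds\,d\mathfrak m=-\Big[\int(c\log\bar r+\mathfrak zc^2\bar r)\,d\mathfrak m\Big]_0^t.$$
Finally,
$$\int\big(H(\bar f)+c\log\bar r+\mathfrak zc^2\bar r\big)d\mathfrak m=\iint\psi\log(\psi/M)+\mathfrak z\int\Xi^2+\int(1-c)\,d\mathfrak m,$$
and the last term is constant in time. This gives the free-energy inequality. ∎
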